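\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\af}{\mathbb{A}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\Del}{\Delta^{\circ}}

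\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\renewcommand{\refname}{Bibliography}
\numberwithin{equation}{section}
\begin{document}
\title{Orbifold Hodge Numbers in Positive Characteristic\\ and on Non-K\"ahler Orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the orbifold Hodge numbers of a complete variety with tame
quotient singularities, in any characteristic, are the Hodge numbers of each
of its projective crepant resolutions. We also prove that $K$-equivalent closed
complex orbifolds have the same orbifold Hodge numbers, with no algebraic or
K\"ahler hypothesis. We apply this to direct images of differential forms and
to Calabi-Yau hypersurfaces in toric varieties.
\end{abstract}

\tableofcontents

\section{Introduction}

Chen and Ruan \cite{CR} attached \emph{orbifold Hodge numbers} to every closed
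complex orbifold, using the Dolbeault cohomology of its twisted sectors. Their
definition also makes sense for a complete variety in characteristic $p$ with
\emph{tame} quotient singularities, that is, with local groups of order prime
to $p$.

One of Ruan's orbifold string theory conjectures \cite{Ru} predicts that these
numbers are the Hodge numbers of any crepant resolution. The first results,
due to Batyrev and Dais \cite{BD} and Batyrev \cite{B2}, concerned global
quotients. Poddar \cite{P} went beyond that case. He computed $h^{1,1}_{orb}$
and $h^{n-2,1}_{orb}$ for complex Calabi-Yau hypersurfaces in simplicial Fano
toric $n$-folds, and deduced the conjecture for them when $n=4$. It was then
proved for all complete complex algebraic orbifolds by Lupercio and Poddar
\cite{LP} and by Yasuda \cite{Y1}, who treated arbitrary $K$-equivalences.

The general proofs give an identity in a Grothendieck ring of varieties and
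recover the Hodge numbers from it by mixed Hodge theory. This leaves two cases
open. In characteristic $p$ the motivic identity survives, and it controls
$\ell$-adic Euler characteristics; see Yasuda \cite{Y2} and, for linearly
reductive group schemes, Satriano and Usatine \cite{SU}. But there the class of
a smooth projective variety is not known to determine its Hodge numbers. A
derived equivalence alone would not determine them either \cite{AB}. For a
non-K\"ahler orbifold there is no Hodge decomposition to start from. The
closest earlier result we know is that of Fu \cite{F}, who treats Hilbert
schemes of points on compact complex surfaces by means of Hodge modules.

We deal with both cases. Theorem \ref{mainp} says that, in any characteristic,
orbifold Hodge numbers are preserved by projective crepant morphisms between
varieties with tame quotient singularities. It allows coefficients in a vector
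bundle and also covers de Rham cohomology. As a consequence we determine
$R\pi_*\Omega^i_Y$ for a crepant resolution $\pi:Y\to X$, and we extend Poddar's
formulas and his comparison theorem to every tame characteristic. Tameness
cannot be dropped. Theorem \ref{mainc} says that any two $K$-equivalent closed
complex orbifolds have the same orbifold Hodge numbers. This is the Hodge
number conjecture in the generality in which Chen and Ruan defined the numbers.

In characteristic $p$ we do not reach the full analogue of Theorem \ref{mainc}.
Our proof needs a projective morphism to a variety with quotient singularities,
so it says nothing about general flops or about non-projective resolutions.

The proof uses no motivic integration and, in characteristic $p$, no resolution
of singularities. We deform the orbifold and its resolution to the normal cone
of a deepest stratum. The resulting $\gm$-action expresses the Hodge numbers of
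both, by one and the same formula, through those of orbifolds with simpler
local groups. Several ingredients have earlier sources. The comparison of two
quotients of a $\gm$-space is that of Thaddeus \cite{Th}. Passing through the
fixed loci of all finite subgroups of $\gm$ resembles the transfer argument of
Bott and Taubes \cite{BT}. Waelder \cite{Wa} used deformation to the normal
cone in the McKay correspondence for elliptic genera. McLean and Ritter
\cite{MR} used the scaling action to prove the McKay correspondence for
isolated singularities, and our function $\phi$ in section 4.3 plays the part
of their Conley-Zehnder index.

Section 2 fixes notation for orbifolds. Section 3 computes the Hodge numbers of
a stack with a $\gm$-action from its fixed locus. Section 4 constructs the
deformation space and studies the twisted sectors of its quotients. Section 5
contains the induction, the main results, the case of Calabi-Yau hypersurfaces
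and some examples.

\section{Orbifolds}

\subsection{Orbifold Structure}

We work in one of two settings.

\noindent\textbf{(A)} The ground field $k$ is algebraically closed of
characteristic $p\ge0$. A \emph{stack} is a separated Deligne-Mumford stack of
finite type whose stabilizers have order invertible in $k$.

\noindent\textbf{(C)} Here $k=\cc$, $p=0$, and a \emph{stack} is a separated
complex analytic Deligne-Mumford stack. The words \'etale and birational mean
locally biholomorphic and bimeromorphic.

Stacks may have nontrivial generic stabilizers. Direct image to the coarse
space is exact on coherent sheaves, so coherent cohomology on a proper stack
has finite total dimension.

\noindent\textbf{Definition}: A \emph{V-stack} is a normal stack $\cS$ which is
\'etale locally of the form $U/G$, where $U$ is smooth and $G$ is a finite
group of order invertible in $k$ acting freely in codimension one.

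Equivalently, $\cS$ is normal and there is a proper quasi-finite morphism
$\cS^{can}\to\cS$ from a smooth stack which is an isomorphism outside
codimension two. The \emph{canonical stack} $\cS^{can}$ is locally $[U/G]$. It
is unique by purity of the branch locus, as in \cite[2.8]{V}. Hence it commutes
with smooth base change, and group actions lift to it. An \emph{orbifold} is a
V-stack which is a variety or a complex space. General V-stacks will arise in
the induction.

Near a given point we can arrange that $G$ fixes its preimage $o\in U$. Then
$G$ is the \emph{local group} at that point. Write $W=T_oU=W^G\oplus N$.
Averaging gives an equivariant \'etale map $U\to W$ sending $o$ to $0$. After
shrinking $U$, the map $U/G\to W/G$ is \'etale, $U=W\times_{W/G}U/G$, and every
fixed locus $U^g$ is connected. We call this a \emph{linear chart}. The map
$U/G\to N/G$ is smooth.

We quote the following from \cite{Te}.

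\begin{lemma}\label{res}
Reduced varieties in characteristic zero and reduced complex spaces have a
resolution by blow-ups which is an isomorphism over the smooth locus and whose
exceptional divisor has simple normal crossings. It commutes with smooth
morphisms and with analytification, and therefore extends to stacks.
\end{lemma}

\noindent\textbf{Definition}: A \emph{model} of a V-stack $\cS$ is a morphism
$\pi:\cS'\to\cS$ of one of the following two kinds.

\noindent(i) A \emph{crepant model}: $\cS'$ is a V-stack, $\pi$ is
representable, proper and birational with a relatively ample line bundle, and
$K_{\cS'}=\pi^*K_{\cS}$.

\noindent(ii) In setting (C) only: the resolution of Lemma \ref{res}.

For a model we write $\cX=\cS^{can}$, $\cY=(\cS')^{can}$ and
\[ E=K_{\cY}-\pi^*K_{\cS}=\sum_l(A_l-1)E_l . \]
The $E_l$ are smooth divisors with normal crossings, and the $A_l$ are positive
rational numbers. A crepant model has $E=0$. A reader interested only in
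characteristic $p$ may put $E=0$ throughout.

\subsection{Orbifold Cohomology}

Fix an isomorphism $e$ onto the roots of unity of $k$ from the subgroup of
$\qq/\zz$ of elements whose order is invertible in $k$. The \emph{angle} of the
root of unity $e(\theta)$ is the representative $\theta\in[0,1)$.

The inertia stack $I\cM$ of a smooth stack $\cM$ is smooth and finite over
$\cM$. Its connected components $\cM_{(g)}$ are the \emph{sectors}. The
\emph{degree shifting number} $\iota_{(g)}$ is the sum of the angles of the
eigenvalues of $g$ on the tangent space.

\noindent\textbf{Definition}: Let $X$ be a proper orbifold, $\cX=X^{can}$, and
let $\cP$ be a bounded complex of vector bundles on $X$. For $i,j\in\qq$ put
\begin{align*}
h^{i,j}_{orb}(X,\cP)&=\sum_{(g)}\dim
H^{j-\iota_{(g)}}\big(\cX_{(g)},\Omega^{i-\iota_{(g)}}\otimes\cP\big),\\
b^{j}_{orb}(X)&=\sum_{(g)}\dim H^{j-2\iota_{(g)}}_{dR}(\cX_{(g)}).
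\end{align*}
Terms with non-integral indices are zero. For $\cP=\cO_X$ we get the
\emph{orbifold Hodge numbers} $h^{i,j}_{orb}(X)$. We call $X$ \emph{Gorenstein}
if all $\iota_{(g)}$ are integers.

It is convenient to use generating functions. Fix a proper space $S$ and a
bounded complex $\cP$ of vector bundles on it. For a smooth stack $\cM$ proper
over $S$, the symbols $H(\cM)$ and $u$ will mean either
\[ H(\cM)=\sum_{i,j}\dim H^j(\cM,\Omega^i\otimes\cP)\,\alpha^i\beta^j,
\qquad u=\alpha\beta, \]
or, when $p>0$,
\[ H(\cM)=\sum_j\dim H^j_{dR}(\cM)\,\alpha^j,\qquad u=\alpha^2 . \]
We compute in the field of rational functions in fractional powers of the
variables.

Let $E=\sum(A_l-1)E_l$ be a divisor on $\cM$ of the kind above. Put
$E_J=\bigcap_{l\in J}E_l$ and $\kappa_l=(u-1)/(u^{A_l}-1)$. Note that
\begin{equation}\label{kappa}
u+\kappa_l-1=u^{A_l}\kappa_l .
\end{equation}
The preimage $\cM_{(g)}\cap E_J$ of $E_J$ in a sector is a union of sectors of
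$E_J$, so it is smooth. Let $\theta_l(g)$ be the angle of $g$ on $\cO(E_l)$.
For a locally constant function $\psi:I\cM\to\qq$ define
\begin{align*}
H_E(\cM_{(g)})&=\sum_JH(\cM_{(g)}\cap E_J)\prod_{l\in J}(\kappa_l-1),\\
H^\psi(\cM,E)&=\sum_{(g)}
u^{\iota_{(g)}+\sum_l(A_l-1)\theta_l(g)+\psi(g)}\,H_E(\cM_{(g)}).
\end{align*}
This is modelled on Batyrev's orbifold $E$-function \cite{B2}. It does not
change if we split some $E_l$ into disjoint pieces or add components with
$A_l=1$. For a proper orbifold, $H^0(\cX,0)$ is the generating function of the
numbers $h^{i,j}_{orb}(X,\cP)$, or of the numbers $b^j_{orb}(X)$.

\section{Facts about Torus Actions}

\subsection{Fixed Loci and Cells}

Let $T=\gm$ act on a smooth stack $\cM$. Let $f:\cM\to S$ be an invariant
morphism, and suppose that the coarse space of $\cM$ has a $T$-linearized
$f$-ample line bundle. In setting (C) we also require these data to be
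\emph{locally algebraic}: over small open subsets of $S$ they are restrictions
of analytifications of algebraic data of the same kind.

The stabilizer in $[\cM/T]$ of a point whose coarse image is fixed is an
extension of $T$ by its stabilizer in $\cM$. This extension splits when we
replace $t$ by $t^d$, where $d$ is a common multiple of the orders of the
stabilizers of $\cM$. We take $d$ invertible in $k$. The following is the
Bia{\l}ynicki-Birula decomposition for stacks \cite[section 5]{AHR}.

\begin{lemma}\label{bb}
After this reparametrization, the reduced preimage $\cM^T$ of the fixed locus
of the coarse space is smooth, $T$ acts trivially on it, and its tangent bundle
is the weight zero part of that of $\cM$. If $f$ is proper, then $\cM$ is the
disjoint union of smooth locally closed substacks $\cF^+$, one for each
component $\cF$ of $\cM^T$. Taking the limit as $t\to0$ is an affine morphism
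$\rho:\cF^+\to\cF$, which is \'etale locally equivariantly isomorphic to the
positive weight part of the normal bundle of $\cF$.
\end{lemma}

The statement is local on $S$, so it applies in both settings. Let $a^\pm(\cF)$
be the ranks of the positive and negative weight parts of the normal bundle.

For the rest of this section $f$ and $S$ are proper. The weight of the ample
line bundle changes strictly, and always in the same direction, between the two
ends of a nontrivial orbit. Using this weight we number the components
$\cF_1,\cF_2,\dots$ so that each $Z_r=\bigcup_{r'\ge r}\cF_{r'}^+$ is closed.

\subsection{An Upper Bound}

We first prove holomorphic Morse inequalities by the local cohomology method of
Wu \cite{Wu}. Consider setting (A). Put $\cF=\cF_r$, $a=a^-(\cF)$ and
$\cU=\cM\setminus Z_{r+1}$. Then $\cF^+$ is closed in $\cU$. Its normal bundle
$\cV$ has rank $a$ and has negative weights along $\cF$.

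The only nonzero local cohomology sheaf of $\Omega^i_{\cU}$ along $\cF^+$ is in
degree $a$. Its filtration by pole order has the quotients
\begin{equation}\label{pole}
\Omega^i_{\cU}|_{\cF^+}\otimes\det\cV\otimes(\mathrm{Sym}^b\cV^\vee)^\vee,
\qquad b\ge0 .
\end{equation}
The largest possible weight of $\Omega^i_{\cU}|_{\cF}$ is that of
$\det\cV^\vee$, and it occurs exactly on
$\Omega^{i-a}_{\cF}\otimes\det\cV^\vee$. So along $\cF$ the bundles
(\ref{pole}) have weights $\le0$. Weight zero occurs only for $b=0$, where it
gives $\Omega^{i-a}_{\cF}$. The ideal of $\cF$ in $\rho_*\cO_{\cF^+}$ has
negative weights, so the same description holds for the direct images of these
bundles under $\rho$. Therefore the complex
\[ Rf_*R\Gamma_{\cF^+}(\Omega^i_{\cU}) \]
has weights $\le0$, and its weight zero part is $Rf_*\Omega^{i-a}_{\cF}[-a]$.

These complexes are the successive cones in the filtration of
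$Rf_*\Omega^i_{\cM}$ by the supports $Z_r$. Hence $Rf_*\Omega^i_{\cM}$ has
weights $\le0$. The inverse action shows that it has weights $\ge0$ as well. So
it is an iterated extension of the complexes $Rf_*\Omega^{i-a}_{\cF}[-a]$.
Tensoring with $\cP$ and taking cohomology, we get the coefficientwise
inequality
\begin{equation}\label{upper}
H(\cM)\le\sum_{\cF}H(\cF)\,u^{a^-(\cF)} .
\end{equation}

The identification of the weight zero part is given by
$\eta\mapsto\rho^*\eta\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_a}{z_a}$,
where the $z$'s are local equations of $\cF^+$. This map commutes with $d$. So
the same argument proves (\ref{upper}) for de Rham cohomology.

In setting (C) we use the algebraic local cohomology functors
\[ R\Gamma_{[Z]}=\varinjlim_b\RHom(\cO/\cI_Z^b,-),\qquad
(*Z)=\varinjlim_b\RHom(\cI_Z^b,-). \]
The successive cones are now the direct images of the left terms in the
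globally defined diagrams
\[ (R\Gamma_{[Z_r]}\Omega^i)(*Z_{r+1})\longleftarrow
\RHom(\cO_{Z_r},\Omega^i)(*Z_{r+1})\longrightarrow\Omega^{i-a}_{\cF}[-a]. \]
Over $\cU$ the middle term is the bundle (\ref{pole}) with $b=0$, placed in
degree $a$. The right arrow restricts it to $\cF$ and projects to weight zero.

Locally on $S$ these diagrams are analytifications of the algebraic ones. The
functor $Rf_*$ commutes with direct limits and, by GAGA on coarse spaces, with
analytification. So the cohomology sheaves of the direct images are sums of
weight spaces. Let $\tau$ be the action of one element of $T$ of infinite
order. Localizing $\cc[\tau]$-modules at the ideal $(\tau-1)$ is an exact
functor which extracts the weight zero parts. By the algebraic computation,
both arrows become isomorphisms after $Rf_*$ and this localization, and
$Rf_*\Omega^i_{\cM}$ has weight zero. Hence (\ref{upper}) holds in setting (C)
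too.

\subsection{A Lower Bound}

Write $|H|$ for the sum of the coefficients of $H$. We show that
\begin{equation}\label{lower}
|H(\cM^T)|\le|H(\cM)| .
\end{equation}
We use the Koszul complex of Carrell and Lieberman \cite{CL}. In characteristic
$p$ it sees only the weights modulo $p$, so it has to be applied repeatedly.

Put $\cM_0=\cM$. If $p=0$, put $\cM_1=\cM^T$ and let $\xi_0$ be the vector
field of the action. If $p>0$, the actions of the infinitesimal subgroups
$\mu_{p^b}\subset T$ lift uniquely to all \'etale charts. Their fixed loci
define smooth closed substacks $\cM_b$, and $\cM_b=\cM^T$ for large $b$. The
group $\mu_{p^{b+1}}/\mu_{p^b}\cong\mu_p$ acts on the charts of $\cM_b$. It
defines a vector field $\xi_b$ on $\cM_b$ with $\xi_b^p=\xi_b$.

In both cases $\xi=\xi_b$ has zero locus $\cM_{b+1}$. At a zero it has the form
$\sum c_qz_q\partial/\partial z_q$ in suitable formal coordinates, with
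$c_q\in k$. So restriction of forms is a quasi-isomorphism
\begin{equation}\label{koszul}
(\Omega^\bullet_{\cM_b},i_\xi)\longrightarrow(\Omega^\bullet_{\cM_{b+1}},0),
\end{equation}
where $i_\xi$ is contraction. Tensor with $\cP$. The hypercohomology spectral
sequence gives $|H(\cM_{b+1})|\le|H(\cM_b)|$, which proves (\ref{lower}) for
Hodge cohomology.

Now consider de Rham cohomology with $p>0$. The Lie derivative
$di_\xi+i_\xi d$ is diagonalizable, with eigenvalues in $\mathbb{F}_p$. So its
kernel $\Omega^{\bullet,\xi}$ is a direct summand of the de Rham complex of
$\cM_b$, with acyclic complement. Form the Cartan complex
\[ K=(\Omega^{\bullet,\xi}[v],\ d+v\,i_\xi),\qquad\deg v=2 . \]
Filtering by powers of $v$ shows that
$\dim H^j(K)+\dim H^{j+1}(K)\le|H(\cM_b)|$. For the corresponding complex on
$\cM_{b+1}$, where $\xi=0$, this is an equality when $j$ is large.

Next filter both complexes by the sum of the form degree and the power of $v$.
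On all but finitely many graded pieces, restriction is the invariant part of
(\ref{koszul}). The remaining pieces have bounded cohomology. So restriction is
an isomorphism on $H^j$ for large $j$, and (\ref{lower}) follows again.

By (\ref{lower}), the inequality (\ref{upper}) is an equality. The same holds
for the inverse action. We have shown the following.

\begin{theorem}\label{hodgebb}
Let $\cM$ be as in section 3.1, with $f$ and $S$ proper. Then
\[ H(\cM)=\sum_{\cF}H(\cF)\,u^{a^-(\cF)}=\sum_{\cF}H(\cF)\,u^{a^+(\cF)} . \]
\end{theorem}

\noindent\textbf{Remark:} For smooth projective varieties and $\cP=\cO$ this is
known. It follows from the motivic decomposition in \cite{Br}.

\section{Twisted Sectors}

\subsection{Local Structure of a Model}

Let $\pi:\cS'\to\cS$ be a crepant model. Some reflexive power of the direct
image of a relatively ample line bundle is invertible. Twisting by its inverse,
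we find a relatively ample line bundle $\cO(-D)$ with $D$ exceptional. After
replacing $D$ by a multiple, $\pi$ is the blow-up of the ideal
$\fa=\pi_*\cO(-D)$. This ideal is defined by orders of vanishing along the
exceptional divisors. We identify those divisors by the argument of Ito and
Reid \cite{IR}, which works in every tame characteristic.

Take an exceptional prime divisor over a linear chart $U/G$, and extend it to a
normalized divisorial valuation $v$ over $U$. The ramification is tame. So the
inertia group is cyclic, say of order $r$ with generator $g$. The element $g$
acts trivially on the residue field, and it acts on the conormal line by a
primitive $r$-th root of unity $\zeta$.

Choose linear coordinates $x_1,\dots,x_n$ on $W$ with $g^*x_q=\zeta^{a_q}x_q$
and $0\le a_q<r$. Let $A(v)=1+v(dx_1\wedge\dots\wedge dx_n)$ be the log
discrepancy. Comparing eigenvalues of $g$ gives
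\[ v(x_q)\equiv a_q,\qquad A(v)\equiv\sum a_q\pmod r . \]
Crepancy and the Hurwitz formula give $A(v)=r$. The form $\bigwedge dx_q/x_q$
has at most a simple pole along $v$, so
\[ r=A(v)\ge\sum v(x_q)\ge\sum a_q . \]
Since $v$ is exceptional over the smooth space $U$, we have $r=A(v)\ge2$. Hence
$g\ne1$ and $\sum a_q>0$. The congruence now forces equality throughout.

Thus $v(x_q)=a_q$, and $v$ has log discrepancy zero for the normal crossing
divisor $x_1\cdots x_n=0$. Such a valuation is monomial. Indeed, it is reached
by blowing up its successive centres, and each centre has to be a stratum. So
$v$ is the monomial valuation with weights $a_q$ along the connected locus
$U^g$. Its valuation ideals are generated by monomials in those $x_q$ with
$a_q>0$, and these are linear forms on $N$.

On the chart, $\fa$ is the invariant part of the intersection of a finite
$G$-stable collection of such ideals. Since $U\to N$ is flat and
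$U=N\times_{N/G}U/G$, it is generated by a homogeneous ideal of $k[N]^G$. This
proves the next lemma for crepant models. For models of the second kind it
follows from Lemma \ref{res}.

\begin{lemma}\label{cone}
In a linear chart, every model is the pull-back under $U/G\to N/G$ of a
projective algebraic morphism $C'\to N/G$ which is equivariant for scaling. A
crepant model is the blow-up of an ideal $\fa$ which is generated in each linear
chart by a homogeneous ideal $\fa_0\subset k[N]^G$.
\end{lemma}

In particular, a model of a smooth stack is an isomorphism. Also
$W^G\times C'\to W/G$ is a model of the same kind as $\pi$. This holds near the
origin by the lemma, and everywhere by scaling.

In setting (C) we can take the chart to be linear for the whole stabilizer of
the point in $\cX$. So $\pi$, and everything we construct from it below, is
locally algebraic over the coarse space of $\cS$. Here we use that analytic
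quotient singularities are \'etale locally quotient singularities, by Artin
approximation.

\subsection{The Deformation Space}

Let $\cS$ be a proper V-stack with coarse space $S$, and let $\pi$ be a model.
Suppose that the largest order $m$ of a local group is greater than $1$. The
locus in $\cX$ where the order is $m$ is a smooth closed substack, given in a
linear chart by $U^G$. The \emph{complexity} of $\cS$ is the pair consisting of
$m$ and the number of connected components of this locus. Pairs are ordered
lexicographically.

Choose one component $\cZ$. Let $\cI$ be its ideal and $c\ge2$ its codimension.
The deformation to the normal cone
\[ \cD=\mathrm{Spec}_{\cX}\bigoplus_{j\in\zz}\cI^js^{-j},\qquad
\cI^j=\cO\ \text{ for }j\le0, \]
is smooth over the line with coordinate $s$. It equals $\cX\times\gm$ where
$s\ne0$, and its zero fibre is the normal bundle $\cN$ of $\cZ$.

Let $\cR$ be the relative spectrum over $\cS$ of the direct image of the same
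algebra, and let $\cC$ be its zero fibre. These are V-stacks, with canonical
stacks $\cD$ and $\cN$. In a linear chart at a point of $\cZ$, let $x$ denote
the coordinates on $N$ and put $y=x/s$. Then $\cR$ is \'etale over
$W^G\times N/G\times\af^1$, where $N$ now has the coordinates $y$.

We extend $\cS'\times\gm$ to a model $\cR'\to\cR$. For a model of the second
kind we take the resolution of Lemma \ref{res}. For a crepant model we blow up
the ideal of all functions which lie in $\fa[s^{\pm1}]$ where $s\ne0$. In a
chart this ideal is $\fa_0(y)$. Indeed, $\fa_0(y)=\fa_0(x)$ where $s\ne0$, by
homogeneity, and the quotient by $\fa_0(y)$ has no $s$-torsion.

So in both cases $\cR'\to\cR$ is locally pulled back from
$W^G\times C'\times\af^1$. It is a model of the same kind as $\pi$, and so is
its zero fibre $\cC'\to\cC$. The canonical stack $\cD'$ of $\cR'$ is smooth over
the line, and its zero fibre is the canonical stack $\cN'$ of $\cC'$. We write
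$E$ for the discrepancy divisor on $\cD'$ and for its restriction to $\cN'$. On
$\cD$ and $\cN$ we put $E=0$.

Let $d$ be invertible in $k$ and divisible by the orders of all stabilizers of
$\cD$ and $\cD'$. Let $T$ act on all these stacks, over $\cS$, by
\[ t\cdot(y,s)=(t^dy,\ t^{-d}s). \]
Then Lemma \ref{bb} applies with no further reparametrization.

The $m$-th power of the standard volume form on a chart of $\cD$ is
$G$-invariant and has degree $md(c-1)$ for $T$. Its divisor on $\cD'$ is $mE$.
Take a fixed point and formal eigencoordinates $z_q$ in which the components of
$E$ are coordinate hyperplanes. Let $w_q$ be the tangent weights. Put
$A(q)=A_l$ if $E_l=\{z_q=0\}$, and $A(q)=1$ otherwise. Comparing degrees, and
arguing in the same way on the zero fibre, we get
\begin{equation}\label{nu}
\sum_qA(q)\,w_q=\nu,\qquad
\nu=\begin{cases}d(c-1)&\text{on }\cD\text{ and }\cD',\\
dc&\text{on }\cN\text{ and }\cN'.\end{cases}
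\end{equation}

Let $\{y=0\}\subset\cR$ be the closure of the image of $\cZ\times\gm$. Define
\[ \cR_+=[(\cR\setminus\{y=0\})/T],\qquad
\cR_-=[(\cR\setminus\{s=0\})/T]=\cS\times B\mu_d . \]
These are proper stacks in our sense. To check tameness, note that at any point
$y\ne0$ of $N$ the norm of a general linear form is a nonvanishing invariant of
degree $m$. So in a chart the stabilizers in $T$ are contained in $\mu_{dm}$.

For any $T$-stack $\cB$ over $\cR$, let $\cB_\pm$ be the preimage of $\cR_\pm$
in $[\cB/T]$. Then $\cR'_+\to\cR_+$ and $\cC'_+\to\cC_+$ are models of proper
V-stacks. Their canonical stacks are $\cD'_+,\cD_+$ and $\cN'_+,\cN_+$.
Moreover
\[ \cD_-=\cX\times B\mu_d,\qquad\cD'_-=\cY\times B\mu_d,\qquad
\cN_-=\cN'_-=\emptyset . \]
Where $s=0$, the local groups of $\cR_+$ and $\cC_+$ are the stabilizers in $G$
of nonzero vectors of $N$. These are proper subgroups, since $N^G=0$. Where
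$s\ne0$, the stack $\cR_+$ is the product of $B\mu_d$ with the complement of
the image of $\cZ$ in $\cS$. Therefore \emph{both $\cR_+$ and $\cC_+$ have
smaller complexity than $\cS$.}

\subsection{Twisted Sectors of the Two Quotients}

Let $\cB$ be any smooth $T$-stack which is finite over $\cD$ or $\cD'$, and
locally algebraic in setting (C). Let $T$ act on $\pp^1$ with weight one, and
put
\[ \bar\cB=\Big[\Big(\cB\times\pp^1\setminus
\big(\{y=0\}\times0\ \cup\ \{s=0\}\times\infty\big)\Big)\Big/T\Big]. \]
The locus removed is the preimage of the unstable locus of $\cR\times\pp^1$ for
the linearization of $\cO(2)$ with weights $\pm1$. All other points of
$\cR\times\pp^1$ are stable. So $\bar\cB$ is a smooth stack whose coarse space
is projective over $S$, equivariantly for the action on the first factor.

The stack $\bar\cB$ is the union of $\cB$ and two fixed divisors, $\cB_+$ with
normal weight $-1$ and $\cB_-$ with normal weight $+1$. Equating the two
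expressions of Theorem \ref{hodgebb} for $H(\bar\cB)$ gives
\begin{equation}\label{wall}
(u-1)\big(H(\cB_+)-H(\cB_-)\big)=
\sum_{\cF\subset\cB^T}H(\cF)\big(u^{a^+(\cF)}-u^{a^-(\cF)}\big).
\end{equation}

Now let $\cB$ be one of $\cD,\cD',\cN,\cN'$, with its divisor $E$ and its
number $\nu$. Let $\psi:I\cS\to\qq$ be locally constant. An automorphism of a
point of $\cR_\pm$ has an image in $I\cS$, and an image $e(\lambda)$ in $T$ with
$\lambda\in(0,1]$. So $\psi-\nu\lambda$ is a locally constant function on
$I\cR_\pm$, and hence on $I\cB_\pm$. We will apply (\ref{wall}) one value of
$\lambda$ at a time. It is essential to include those $\lambda$ whose
denominator is divisible by $p$, although they give no sectors.

Let $\lambda\in\qq\cap(0,1]$. Write $\lambda\equiv\lambda'+\lambda''$ modulo
$\zz$, where the denominator of $\lambda'$ is invertible in $k$ and that of
$\lambda''$ is a power $p^b$. If $p=0$ we take $\lambda''=0$ and read $p^b$ as
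$1$. Consider the stack of pairs $(z,\gamma)$, where $z$ is a point of $\cB$ and
$\gamma$ is an automorphism of its image in $[\cB/T]$ lying over $e(\lambda')$.
It is smooth and finite over $\cB$, being the pull-back of a union of sectors of
the stack $[\cB/\langle e(\lambda')\rangle]$. Let $I_\lambda\cB$ be its
$\mu_{p^b}$-fixed substack.

An equivariant bundle on $\cB$ splits over $I_\lambda\cB$ into summands on which
$\gamma$ acts by some $e(\theta)$ and $\mu_{p^b}$ acts with some weight $w$. We
call the fractional part $\{\theta+w\lambda''\}$ the angle of the summand. The
tangent bundle of $I_\lambda\cB$ is the part of angle zero in that of $\cB$.
Define a locally constant function on $I_\lambda\cB$ by
\[ \epsilon_\lambda=(\text{sum of the tangent angles})
+\sum_l(A_l-1)(\text{angle of }\cO(E_l))+\psi-\nu\lambda . \]
We have $I(\cB_\pm)=\bigsqcup_\lambda(I_\lambda\cB)_\pm$, where the terms with
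$\lambda''\notin\zz$ are empty. The orbit direction has angle zero, so the sum
of the tangent angles is the degree shifting number in $\cB_\pm$.

Apply (\ref{wall}) to each component of $I_\lambda E_J$. Multiply by
$u^{\epsilon_\lambda}\prod_{l\in J}(\kappa_l-1)$, and sum over the components,
over $J$ and over $\lambda$. Only finitely many terms are nonzero. The left
side becomes
\[ (u-1)\big(H^{\psi-\nu\lambda}(\cB_+,E)-H^{\psi-\nu\lambda}(\cB_-,E)\big). \]

We compute the right side. Since $[\cB^T/T]=\cB^T\times BT$, the fixed locus of
$I_\lambda\cB$ is $I(\cB^T)$ for every $\lambda$. Fix a sector $\cF_{(g)}$ of
$\cB^T$. At a general point of it, choose coordinates $z_q$ as in (\ref{nu})
which also diagonalize $g$, with tangent angles $\theta_q$. On $I_\lambda\cB$
the angle of the $q$-th direction is $\{\theta_q+w_q\lambda\}$. By (\ref{nu}),
\[ \epsilon_\lambda=\psi(g)+\phi(\lambda),\qquad
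\phi(\lambda)=\sum_qA(q)\big(\theta_q-\lfloor\theta_q+w_q\lambda\rfloor\big). \]
Put $\delta_q^\pm=1$ if $\theta_q+w_q\lambda\in\zz$ and $\pm w_q>0$, and
$\delta_q^\pm=0$ otherwise. The one-sided limits of the step function $\phi$
are
\[ \phi(\lambda-0)=\phi(\lambda)+\sum_qA(q)\delta_q^+,\qquad
\phi(\lambda+0)=\phi(\lambda)+\sum_qA(q)\delta_q^- . \]

The numbers $a^\pm$ of $\cF_{(g)}$ in $I_\lambda\cB$ are $\sum_q\delta_q^\pm$.
Consider the effect of putting $l$ into $J$. If $E_l$ does not contain
$\cF_{(g)}$, then $g$ and $T$ act trivially on $\cO(E_l)$ along $\cF_{(g)}$. So
$E_l$ meets $\cF_{(g)}$ transversally and $a^\pm$ do not change. If
$E_l=\{z_q=0\}$ contains $\cF_{(g)}$, then the $q$-th direction is deleted. The
two choices for such an $l$ together give the factor
\[ u^{\delta_q^\pm}+\kappa_l-1=\kappa_l\,u^{A(q)\delta_q^\pm}, \]
by (\ref{kappa}). Hence the total contribution of $\cF_{(g)}$ is
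\[ H_E(\cF_{(g)})\,u^{\psi(g)}\sum_{0<\lambda\le1}
\big(u^{\phi(\lambda-0)}-u^{\phi(\lambda+0)}\big). \]
This sum telescopes to $u^{\phi(+0)}-u^{\phi(1+0)}$. By (\ref{nu}) we have
$\phi(\lambda+1)=\phi(\lambda)-\nu$. We have proved the following.

\begin{theorem}\label{tele}
For $\cB=\cD,\cD',\cN$ or $\cN'$,
\[ (u-1)\big(H^{\psi-\nu\lambda}(\cB_+,E)-H^{\psi-\nu\lambda}(\cB_-,E)\big)
=(1-u^{-\nu})\,\Phi(\cB). \]
Here $\Phi(\cB)=\sum H_E(\cF_{(g)})\,u^{\psi(g)+\phi(+0)}$, summed over the
sectors of $\cB^T$, and
\[ \phi(+0)=\sum_qA(q)\theta_q+\sum_{\theta_q=0,\ w_q<0}A(q). \]
\end{theorem}

\section{Orbifold Hodge Numbers}

\subsection{Induction on the Local Groups}

Let $\pi$ be a model of a proper V-stack $\cS$. We claim that
$H^\psi(\cX,0)=H^\psi(\cY,E)$ for all $\psi:I\cS\to\qq$ and all $\cP$. We use
induction on the complexity. If $m=1$, then $\pi$ is an isomorphism. Otherwise
we use the construction of section 4.2.

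First apply the inductive hypothesis to $\cC'_+\to\cC_+$, with the function
$\psi-dc\lambda$ and the pull-back of $\cP$. Since $\cN_-$ and $\cN'_-$ are
empty and $1-u^{-dc}\ne0$, Theorem \ref{tele} gives $\Phi(\cN)=\Phi(\cN')$.

The fixed loci of $\cD$ and $\cD'$ are those of $\cN$ and $\cN'$. At each fixed
point there is one more tangent direction, that of $s$. It has $\theta_q=0$,
$w_q=-d$ and $A(q)=1$. Hence
\[ \Phi(\cD)=u\,\Phi(\cN)=u\,\Phi(\cN')=\Phi(\cD'). \]

Next apply the inductive hypothesis to $\cR'_+\to\cR_+$, with the function
$\psi-\nu\lambda$ where $\nu=d(c-1)$. Theorem \ref{tele} for $\cD$ and $\cD'$
now gives
\[ H^{\psi-\nu\lambda}(\cX\times B\mu_d,0)=
H^{\psi-\nu\lambda}(\cY\times B\mu_d,E). \]
The two sides are $H^\psi(\cX,0)$ and $H^\psi(\cY,E)$, each multiplied by the
nonzero factor $\sum_{j=1}^du^{-j(c-1)}$. This completes the induction.

\begin{theorem}\label{model}
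For every model of a proper V-stack $\cS$ and every locally constant function
$\psi:I\cS\to\qq$, we have $H^\psi(\cX,0)=H^\psi(\cY,E)$.
\end{theorem}

\subsection{Change of Resolution}

In this section we are in setting (C), with $\cP=\cO$. Two closed complex
orbifolds $X$ and $Y$ are \emph{$K$-equivalent} if some compact complex manifold
has bimeromorphic morphisms to both, with equal relative canonical divisors. By
Theorem \ref{model}, their orbifold Hodge polynomials are $H_E(M_X)$ and
$H_E(M_Y)$, where $M_X$ and $M_Y$ are the resolutions of Lemma \ref{res}. We
compare these by the usual weak factorization argument, as in \cite{Ve}. It
needs the following two results, from \cite{RYY,St} and
\cite[Theorem 0.3.1]{AKMW} respectively.

\begin{lemma}\label{blow}
For a compact complex manifold $M$, the projectivization of a vector bundle of
rank $c$ has Hodge polynomial $H(M)(u^c-1)/(u-1)$. If $\widetilde M$ is the
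blow-up of $M$ along a submanifold $Z$, with exceptional divisor $E_0$, then
$H(\widetilde M)-H(E_0)=H(M)-H(Z)$.
\end{lemma}

\begin{lemma}\label{wf}
Let $M\dashrightarrow M'$ be a bimeromorphic map of compact complex manifolds
which is an isomorphism between the complements of simple normal crossing
divisors. It is a chain of blow-ups and blow-downs whose centres are smooth, lie
in the boundary and have normal crossings with it. Up to some index the members
of the chain map to $M$, and from that index on they map to $M'$.
\end{lemma}

Let $Z\subset M$ be a connected centre of codimension $c$ which has normal
crossings with $E$ and lies exactly in $E_1,\dots,E_r$. The exceptional divisor
has $A_0=c-r+A_1+\dots+A_r$. For a set $J$ of old indices put
$J'=J\cap\{1,\dots,r\}$. By Lemma \ref{blow}, blowing up $Z$ changes $H_E(M)$ by
\[ \sum_JH(Z\cap E_J)\Big(\kappa_0\,\frac{u^{c-|J'|}-1}{u-1}-1\Big)
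\prod_{l\in J}(\kappa_l-1). \]
The manifold $Z\cap E_J$ does not depend on $J'$. By (\ref{kappa}), the sum over
$J'$ produces the factor
\[ \Big(\kappa_0\,\frac{u^{A_0}-1}{u-1}-1\Big)\prod_{l=1}^r\kappa_l=0 . \]
So $H_E(M)$ is unchanged.

By embedded resolution, blow-ups of this kind bring $M_X$ and $M_Y$ into the
situation of Lemma \ref{wf}. On each member of the chain let $E$ be the
relative canonical divisor over $X$ or over $Y$. The two choices agree on a
member which maps to both. Hence $H_E(M_X)=H_E(M_Y)$.

\subsection{Main Results}

Theorem \ref{model} with $E=0$ and $\psi=0$ gives our first main result.

\begin{theorem}\label{mainp}
Let $X$ and $Y$ be complete varieties with tame quotient singularities over an
algebraically closed field of characteristic $p\ge0$. Let $\pi:Y\to X$ be a
projective birational morphism with $K_Y=\pi^*K_X$. Then
\[ h^{i,j}_{orb}(X,\cP)=h^{i,j}_{orb}(Y,\pi^*\cP) \]
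for all $i,j$ and every bounded complex $\cP$ of vector bundles on $X$. If
$p>0$, then also $b^j_{orb}(X)=b^j_{orb}(Y)$ for all $j$. In particular, if $Y$
is smooth, then $h^{i,j}_{orb}(X)=\dim H^j(Y,\Omega^i_Y)$.
\end{theorem}

Section 5.2 gives the second.

\begin{theorem}\label{mainc}
Any two $K$-equivalent closed complex orbifolds have the same orbifold Hodge
numbers. In particular, the orbifold Hodge numbers of a closed complex orbifold
are the Dolbeault Hodge numbers of each of its crepant resolutions, projective
or not.
\end{theorem}

\begin{corollary}
In Theorem \ref{mainp}, let $p>0$ and let $Y$ be smooth. Then the Hodge-de Rham
spectral sequence of $Y$ degenerates at the first page if and only if that of
every sector of $X$ does.
\end{corollary}

\noindent\textbf{Proof} On a smooth proper stack, the total dimension of Hodge
cohomology minus that of de Rham cohomology is nonnegative, and it is zero
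exactly when the sequence degenerates. By Theorem \ref{mainp}, this difference
for $Y$ is the sum of the differences for the sectors of $X$.

\begin{corollary}
In Theorem \ref{mainp}, let $X$ be projective and Gorenstein and let $Y$ be
smooth. Write $\sigma_{(g)}:\cX_{(g)}\to X$ for the natural maps. Then for every
$i$ there is an isomorphism in $D^b(X)$
\[ R\pi_*\Omega^i_Y\ \cong\ \bigoplus_{(g)}
\sigma_{(g)*}\Omega^{i-\iota_{(g)}}_{\cX_{(g)}}[-\iota_{(g)}] . \]
In particular $\pi_*\Omega^i_Y$ is reflexive, and $R^j\pi_*\Omega^i_Y=0$ for
$j>i$.
\end{corollary}

\noindent\textbf{Proof} Call the two sides $F$ and $F'$. Theorem \ref{mainp}
says that $\dim\Hom(K,F)=\dim\Hom(K,F')$ for every bounded complex $K$ of vector
bundles. Truncating a locally free resolution far to the left extends this to
all $K\in D^b(X)$. We finish with the argument of Auslander and Bongartz, in the
triangulated form of \cite{JSZ}.

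Let $h:F\to F'^{\oplus r}$ have a basis of $\Hom(F,F')$ as its components, and
let $K$ be its cone. For $L\in D^b(X)$ the long exact sequence
\[ \cdots\to\Hom(F[1],L)\to\Hom(K,L)\to\Hom(F'^{\oplus r},L)\to\Hom(F,L) \]
terminates on the left. So the cokernel of the last map has the same dimension
for $L=F$ as for $L=F'$, where it is zero. Hence $h$ is a split monomorphism.
The category $D^b(X)$ has the Krull-Schmidt property, so if $F\ne0$ then $F$ and
$F'$ have a common indecomposable summand. Cancel it and repeat. When $F=0$ we
have $\Hom(F',F')=0$, so $F'=0$ too.

\subsection{Calabi-Yau Hypersurfaces}

Let $\Delta$ be a reflexive polytope of dimension $n\ge4$ with polar polytope
$\Del$. Suppose that its normal fan is simplicial and that the multiplicity of
every cone is invertible in $k$. Let $V\subset\pp_\Delta$ be an anticanonical
hypersurface over $k$ which is nondegenerate. This means that its intersection
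with each torus orbit is empty or smooth of codimension one.

The sectors of the toric stack are orbit closures. They and their degree
shifting numbers are determined by the fan \cite[Theorem 1]{P}. The canonical
stack of $V$ is its preimage in the toric stack. Its inertia stack is obtained
by cutting each toric sector $\cQ$ with a smooth hypersurface $\cW$, and the
degree shifting numbers are unchanged. We check that $H(\cW)$, with $\cP=\cO$,
depends only on $\Delta$ and the sector.

Let $r=\dim\cQ\ge1$ and $L=\cO(\cW)$. Theorem \ref{hodgebb}, applied to a
general one-parameter subgroup, shows that $H(\cQ)$ is determined by the fan.
Bott vanishing holds on toric varieties in every characteristic \cite{BTLM}:
the sheaves of reflexive differentials, twisted by an ample line bundle, have no
higher cohomology. By Serre duality, $H^j(\cQ,\Omega^i\otimes L^{-b})=0$ for
$j<r$ and $b>0$. Now use the sequences
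\begin{gather*}
0\to\Omega^i_{\cQ}\otimes L^{-1}\to\Omega^i_{\cQ}\to\Omega^i_{\cQ}|_{\cW}\to0,\\
0\to\Omega^{i-1}_{\cW}\otimes L^{-1}\to\Omega^i_{\cQ}|_{\cW}\to\Omega^i_{\cW}\to0
\end{gather*}
and their twists. Induction on $i$ shows that
$H^j(\cW,\Omega^i\otimes L^{-b})=0$ for $b>0$ and $i+j<r-1$. It follows that
$h^{i,j}(\cW)=h^{i,j}(\cQ)$ in the same range. Duality gives the range
$i+j>r-1$.

The middle row is then determined by the numbers $\chi(\Omega^i_{\cW})$. The two
sequences express these through the numbers $\chi(\Omega^i_{\cQ}\otimes L^{-b})$.
The latter do not depend on $k$, because $\cQ$ is smooth, proper and tame over
the localization of $\zz$ in which the multiplicities are inverted.

Let $\widehat V$ be a maximal projective crepant partial (MPCP) resolution of
$V$ \cite{B1}. Call it \emph{tame} if the cones whose orbits meet it have
multiplicities invertible in $k$. Its cones lie over empty lattice simplices, so
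its twisted sectors have $\iota\ge2$ and do not contribute to $h^{i,1}_{orb}$.
For $n=4$ the cones whose orbits meet $\widehat V$ are unimodular, so
$\widehat V$ is smooth and tame.

Write $l$ and $l^*$ for the numbers of lattice points and of interior lattice
points, and $\widehat F$ for the face dual to $F$. Combining the above with
Theorem \ref{mainp} and with the complex formulas of \cite{P}, we obtain the
following.

\begin{theorem}\label{cy}
Under these hypotheses all $h^{i,j}_{orb}(V)$ have the same values as over
$\cc$. In particular
\begin{align*}
h^{1,1}_{orb}(V)&=l(\Del)-n-1-\sum_{\dim F^\circ=n-1}l^*(F^\circ)
+\sum_{\dim F^\circ=n-2}l^*(F^\circ)\,l^*(\widehat{F^\circ}),\\
h^{n-2,1}_{orb}(V)&=l(\Delta)-n-1-\sum_{\dim F=n-1}l^*(F)
+\sum_{\dim F=n-2}l^*(F)\,l^*(\widehat F),
\end{align*}
where $F$ and $F^\circ$ run over faces of $\Delta$ and $\Del$. Every tame MPCP
resolution satisfies $h^{i,j}_{orb}(\widehat V)=h^{i,j}_{orb}(V)$ and
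$h^{i,1}(\widehat V)=h^{i,1}_{orb}(V)$ for all $i,j$. For $n=4$, every MPCP
resolution satisfies $h^{i,j}(\widehat V)=h^{i,j}_{orb}(V)$ for all $i,j$.
\end{theorem}

\begin{corollary}
If $V^\circ\subset\pp_{\Del}$ satisfies the same hypotheses, then
$h^{i,j}_{orb}(V)=h^{n-1-i,j}_{orb}(V^\circ)$ for all $i,j$.
\end{corollary}

\noindent\textbf{Proof} By Theorem \ref{cy} we may take $k=\cc$. There the
orbifold Hodge numbers are the stringy Hodge numbers \cite{Y1}, for which the
duality is the theorem of Batyrev and Borisov \cite{BB}.

\subsection{Examples}

Take $\pp_\Delta=\pp(1,1,2,2,2)$, as in \cite{P}. The multiplicities of the
cones of $\pp_\Delta$ and $\pp_{\Del}$, and the normalized volumes of the two
simplices, are powers of $2$. So for odd $p$ the sums of the vertex monomials
define nondegenerate hypersurfaces, and Theorem \ref{cy} applies to both. In
every odd characteristic, all their MPCP resolutions have
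$(h^{1,1},h^{2,1})=(2,86)$ and $(86,2)$ respectively.

Next let $B$ be any smooth projective surface in characteristic $p>0$. It need
not lift to characteristic zero or satisfy Hodge symmetry. For $n<p$ the
symmetric product $B^{(n)}$ is a tame orbifold, and the Hilbert scheme $B^{[n]}$
is a projective crepant resolution of it \cite[chapter 7]{BK}. The sector of a
permutation with $a_r$ cycles of length $r$ has coarse space $\prod_rB^{(a_r)}$
and degree shifting number $n-\sum a_r$. So Theorem \ref{mainp} shows that the
formula of G\"ottsche and Soergel \cite{GS} holds modulo $z^p$:
\[ \sum_nH(B^{[n]})z^n\equiv\prod_{r\ge1}\prod_{i,j}
\big(1-(-1)^{i+j}\alpha^i\beta^ju^{r-1}z^r\big)^{-(-1)^{i+j}h^{i,j}(B)} . \]

Finally, Theorem \ref{mainp} fails without tameness. Let $B$ be an ordinary
abelian surface in characteristic $2$. The quotient $B/\{\pm1\}$ has rational
double points, and its minimal resolution $Y$ is a K3 surface \cite{K}. This
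resolution is projective and crepant, and $H^0(Y,\Omega^1)=0$ by \cite{RS}. But
$-1$ acts trivially on $H^0(B,\Omega^1)$. So the untwisted sector of
$[B/\{\pm1\}]$ already has $h^{1,0}=2$.

\begin{thebibliography}{99}

\bibitem{AKMW} D.~Abramovich, K.~Karu, K.~Matsuki and J.~W{\l}odarczyk,
\emph{Torification and factorization of birational maps}, J. Amer. Math. Soc.
\textbf{15} (2002).

\bibitem{AB} N.~Addington and D.~Bragg, \emph{Hodge numbers are not derived
invariants in positive characteristic}, Math. Ann. \textbf{387} (2023).

\bibitem{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem
for algebraic stacks}, Ann. of Math. \textbf{191} (2020).

\bibitem{B1} V.~Batyrev, \emph{Dual polyhedra and mirror symmetry for Calabi-Yau
hypersurfaces in toric varieties}, J. Algebraic Geom. \textbf{3} (1994).

\bibitem{B2} V.~Batyrev, \emph{Non-Archimedean integrals and stringy Euler
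numbers of log-terminal pairs}, J. Eur. Math. Soc. \textbf{1} (1999).

\bibitem{BB} V.~Batyrev and L.~Borisov, \emph{Mirror duality and
string-theoretic Hodge numbers}, Invent. Math. \textbf{126} (1996).

\bibitem{BD} V.~Batyrev and D.~Dais, \emph{Strong McKay correspondence,
string-theoretic Hodge numbers and mirror symmetry}, Topology \textbf{35}
(1996).

\bibitem{BT} R.~Bott and C.~Taubes, \emph{On the rigidity theorems of Witten},
J. Amer. Math. Soc. \textbf{2} (1989).

\bibitem{BK} M.~Brion and S.~Kumar, \emph{Frobenius Splitting Methods in
Geometry and Representation Theory}, Birkh\"auser, 2005.

\bibitem{Br} P.~Brosnan, \emph{On motivic decompositions arising from the method
of Bia{\l}ynicki-Birula}, Invent. Math. \textbf{161} (2005).

\bibitem{BTLM} A.~Buch, J.~Thomsen, N.~Lauritzen and V.~Mehta, \emph{The
Frobenius morphism on a toric variety}, Tohoku Math. J. \textbf{49} (1997).

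\bibitem{CL} J.~Carrell and D.~Lieberman, \emph{Holomorphic vector fields and
Kaehler manifolds}, Invent. Math. \textbf{21} (1973).

\bibitem{CR} W.~Chen and Y.~Ruan, \emph{A new cohomology theory of orbifold},
Comm. Math. Phys. \textbf{248} (2004).

\bibitem{F} L.~Fu, \emph{Twisted Hodge groups and deformation theory of Hilbert
schemes of points on surfaces via Hodge modules}, preprint, 2024.

\bibitem{GS} L.~G\"ottsche and W.~Soergel, \emph{Perverse sheaves and the
cohomology of Hilbert schemes of smooth algebraic surfaces}, Math. Ann.
\textbf{296} (1993).

\bibitem{IR} Y.~Ito and M.~Reid, \emph{The McKay correspondence for finite
subgroups of $SL(3,\cc)$}, alg-geom/9411010.

\bibitem{JSZ} B.~Jensen, X.~Su and A.~Zimmermann, \emph{Degeneration-like orders
in triangulated categories}, J. Algebra Appl. \textbf{4} (2005).

\bibitem{K} T.~Katsura, \emph{On Kummer surfaces in characteristic 2}, Proc.
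Intern. Symp. on Algebraic Geometry (Kyoto, 1977).

\bibitem{LP} E.~Lupercio and M.~Poddar, \emph{The global McKay-Ruan
correspondence via motivic integration}, Bull. London Math. Soc. \textbf{36}
(2004).

\bibitem{MR} M.~McLean and A.~Ritter, \emph{The McKay correspondence for
isolated singularities via Floer theory}, arXiv:1802.01534.

\bibitem{P} M.~Poddar, \emph{Orbifold Hodge numbers of Calabi-Yau
hypersurfaces}, Pacific J. Math. \textbf{208} (2003). Theorem numbers refer to
the 2001 preprint.

\bibitem{RYY} S.~Rao, S.~Yang and X.~Yang, \emph{Dolbeault cohomologies of
blowing up complex manifolds}, J. Math. Pures Appl. \textbf{130} (2019).

\bibitem{Ru} Y.~Ruan, \emph{Stringy geometry and topology of orbifolds},
math/0011149.

\bibitem{RS} A.~Rudakov and I.~Shafarevich, \emph{Inseparable morphisms of
algebraic surfaces}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{40} (1976).

\bibitem{SU} M.~Satriano and J.~Usatine, \emph{McKay correspondence for linearly
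reductive finite group schemes in positive characteristic}, arXiv:2608.05020.

\bibitem{St} J.~Stelzig, \emph{The double complex of a blow-up}, Int. Math. Res.
Not. (2021).

\bibitem{Te} M.~Temkin, \emph{Functorial desingularization over $\qq$:
boundaries and the embedded case}, Israel J. Math. \textbf{224} (2018).

\bibitem{Th} M.~Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer.
Math. Soc. \textbf{9} (1996).

\bibitem{Ve} W.~Veys, \emph{Zeta functions and `Kontsevich invariants' on
singular varieties}, Canad. J. Math. \textbf{53} (2001).

\bibitem{V} A.~Vistoli, \emph{Intersection theory on algebraic stacks and on
their moduli spaces}, Invent. Math. \textbf{97} (1989).

\bibitem{Wa} R.~Waelder, \emph{Equivariant elliptic genera and local McKay
correspondences}, Asian J. Math. \textbf{12} (2008).

\bibitem{Wu} S.~Wu, \emph{On the instanton complex of holomorphic Morse theory},
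Comm. Anal. Geom. \textbf{11} (2003).

\bibitem{Y1} T.~Yasuda, \emph{Twisted jets, motivic measures and orbifold
cohomology}, Compos. Math. \textbf{140} (2004).

\bibitem{Y2} T.~Yasuda, \emph{Motivic integration over Deligne-Mumford stacks},
Adv. Math. \textbf{207} (2006).

\end{thebibliography}

\end{document}
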